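\documentclass[a4paper, british, oneside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Ga}{\mathbb{G}_{\mathrm{a}}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\PP}{\mathbb{P}}
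\newcommand{\Aff}{\mathbb{A}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\uni}{\mathrm{uni}}

\title{N\'eron models of groups without unirational subgroups via formal smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that a smooth algebraic group without non-trivial unirational subgroups
  has a N\'eron model of finite type over every excellent Dedekind scheme.
  For commutative groups this is Conjecture~II of Bosch, L\"utkebohmert and Raynaud,
  which was known for perfect residue fields and for groups with a regular compactification.
  The proof rests on Dittmann's observation that an ultraproduct of local rings at varying places
  is formally smooth over the function field, and it needs no resolution of singularities.
  We also obtain a Mordell--Weil theorem for arbitrary smooth groups over finitely generated fields.
  In particular, a connected linear algebraic group over an infinite finitely generated field
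  has Zariski dense rational points if and only if it is unirational.
\end{abstract}

\maketitle

\section{Introduction}

N\'eron proved that an abelian variety over the function field $K$ of a Dedekind scheme $S$
extends to a smooth group scheme over $S$ in a best possible way.
The notion makes sense for any smooth $K$-group $G$ of finite type.
A \emph{N\'eron model} of $G$ is a smooth separated $S$-scheme $\mathcal{G}$ of finite type with generic fibre $G$
such that, for every smooth $S$-scheme $Y$, every $K$-morphism $Y_K \to G$ extends uniquely to an $S$-morphism $Y \to \mathcal{G}$.
If $\mathcal{G}$ is only required to be locally of finite type, it is called a \emph{N\'eron lft-model}.
Here we ask which groups have a N\'eron model.

The local question is well understood.
Over an excellent discrete valuation ring (DVR), a commutative group has a N\'eron model
precisely if it contains neither $\Ga$ nor $\Gm$ over the fraction field of the strict henselisation
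\cite[10.2/1]{BLR}.
The global difficulty is that the local models must fit together at all but finitely many closed points.
This is harmless in characteristic zero.
In positive characteristic, where there are wound unipotent groups and pseudo-abelian varieties,
Bosch, L\"utkebohmert and Raynaud proposed the following.

\begin{conjecture}[{\cite[Section~10.3]{BLR}}]
  Let $S$ be an excellent Dedekind scheme with function field $K$,
  and let $G$ be a smooth commutative $K$-group of finite type.
  \begin{enumerate}
  \item[(I)] If $G$ does not contain $\Ga$, then $G$ has a N\'eron lft-model over $S$.
  \item[(II)] If $G$ contains no non-trivial unirational subgroup, then $G$ has a N\'eron model over $S$.
  \end{enumerate}
\end{conjecture}

They reduced the second statement to a case of resolution of singularities.

\begin{theorem}[{\cite[10.3/5]{BLR}}]
  Conjecture~II holds for $G$ if $G$ has a regular compactification.
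\end{theorem}

Such a compactification exists in dimension at most three \cite{CP}.
An unconditional result in all dimensions came much later,
from a duality theory for relatively perfect unipotent groups.

\begin{theorem}[{Overkamp--Suzuki \cite{OS}}]
  Conjectures~I and~II hold if all closed points of $S$ have perfect residue fields.
  Without this assumption, Conjecture~I is false.
\end{theorem}

The perfectness assumption already excludes the affine line over $\mathbb{F}_p(u)$.
To our knowledge, Conjecture~II has remained open for imperfect residue fields.

We approach it through an idea of Dittmann \cite{Dit},
who studies the existential theory of almost all completions of a function field $K$.
An ultraproduct of these completions contains $K$ as a trivially valued subfield,
and its residue field is usually inseparable over $K$.
Dittmann observes that its valuation ring is nonetheless \emph{formally smooth} over $K$,
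and that this property can take the place of separability.
The same property governs the integral points of algebraic groups, as the following example suggests.

\begin{example}\label{ex:basic}
  Let $K = \mathbb{F}_p(a)$ with $p > 2$, and let $G \subseteq \Ga^2$ be given by $y^p = z + az^p$.
  Its closure in $\PP^2$ is a regular curve of positive arithmetic genus,
  so $G$ has no non-trivial unirational subgroup.
  Consider the two $K$-algebra structures on the DVR $\mathbb{F}_p(b)[\![\varpi]\!]$ given by
  \[ a \mapsto b^p + \varpi \qquad\text{and}\qquad a \mapsto b^p - \varpi^{p-1}. \]
  In both cases the fraction field is separable over $K$ and the residue field is $K(a^{1/p})$,
  but only the first algebra is formally smooth.
  In the first case the equation reads $(y-bz)^p = z + \varpi z^p$.
  If $z$ had a pole of order $m$, the right-hand side would have value $1-pm$, which is not divisible by $p$.
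  Hence all points of $G$ over the fraction field are integral.
  In the second case $(y,z) = (b/\varpi, 1/\varpi)$ is a non-integral point.
\end{example}

Our main result proves Conjecture~II, and does so without commutativity.

\begin{theorem}[Corollary~\ref{cor:neron}, Proposition~\ref{prop:converse}]\label{thm:intro-neron}
  Let $S$ be an excellent Dedekind scheme with function field $K$, and let $G$ be a smooth $K$-group of finite type.
  If $G$ contains no non-trivial unirational subgroup, then $G$ has a N\'eron model over $S$.
  The converse holds if $S$ is a curve over a field, or if infinitely many closed points of $S$ have perfect residue field.
\end{theorem}

For commutative groups over curves, the converse is already part of \cite[10.3/5]{BLR}.

We deduce the existence statement from a more precise result, Theorem~\ref{thm:generic},
which holds over normal bases of any dimension.
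Let $G_\uni$ be the largest subgroup of $G$ that is unirational over the separable closure of $K$.
Roughly speaking, the result says that at almost all places, every pole of a point of $G$ comes from $G_\uni$.
Applied to all prime divisors of a projective variety over $\mathbb{F}_p$, it gives a finiteness theorem.

\begin{theorem}[Theorem~\ref{thm:mw}, Corollary~\ref{cor:dense}]\label{thm:intro-mw}
  Let $K$ be a finitely generated field and $G$ a smooth $K$-group of finite type.
  \begin{enumerate}
  \item The group $G(K)/G_\uni(K)$ is finitely generated. It is finite if $G$ is affine.
  \item If $K$ is infinite and $G$ is affine and connected,
    then $G(K)$ is Zariski dense in $G$ if and only if $G$ is unirational.
  \end{enumerate}
\end{theorem}

The relation between rational points and unirational subgroups of unipotent groups
over global function fields goes back to a question of Oesterl\'e \cite{Oes}.
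In that setting the N\'eron models of \cite{OS} are available, and we claim no novelty.
Our concern is with fields of positive characteristic and transcendence degree at least two.

The proof of Theorem~\ref{thm:generic} starts from non-integral points at infinitely many places and forms their ultraproduct.
This is a point over a valued field of higher rank, whose valuation ring has a formally smooth DVR as a quotient.
The passage to this quotient is the step at which \cite{Dit} assumes a weak form of resolution of singularities.
For groups, a compactification theorem from \cite{BLR} makes the assumption unnecessary.
We are left with a pole over a formally smooth DVR.
We move it to a closed point of the projective line, where it is the pole of a rational curve in $G$.

\section{Formal smoothness at almost all places}
\label{sec:fs}

Throughout, ``almost all'' means all but finitely many.
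We write $K^\sep$ and $\overline{K}$ for a separable and an algebraic closure of a field $K$.
No restriction is made on the characteristic, although the results are classical in characteristic zero.

\begin{definition}
  A DVR $\OO$ containing a field $K$ is \emph{formally smooth over $K$}
  if $\OO \otimes_K K'$ is regular for every finite purely inseparable extension $K'/K$.
\end{definition}

In other words, $\OO$ is geometrically regular over $K$.
By \cite[Chapitre~0, Th\'eor\`eme~22.5.8]{EGA}, this is equivalent to the lifting property for the adic topology
which serves as the definition in \cite{Dit}.

\begin{remark}\label{rem:points}
  Let $X$ be a separated scheme of finite type over a noetherian ring, and consider algebras over that ring.
  A point of $X$ with values in a local ring factors through every affine open subscheme containing the image of the closed point.
  This has two consequences which we use freely.
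  Firstly, if $V$ is a valuation ring of a field $L$ and $L_0 \subseteq L$ is a subfield,
  then $X(V) \cap X(L_0) = X(V \cap L_0)$ inside $X(L)$.
  Secondly, $X$ commutes with ultraproducts of local rings, as one sees on a finite affine cover.
\end{remark}

For the rest of this section, $R$ is a noetherian normal domain with fraction field $K$.
We assume that $R$ is \emph{Japanese}, i.e.\ its integral closure in every finite extension of $K$ is a finite $R$-module.
This holds if $R$ is excellent.
For a prime $\pp$ of height one, let $\OO_\pp$ be a strict henselisation of $R_\pp$, and let $L_\pp = \Frac(\OO_\pp)$.

Let $(\pp_i)_{i \in I}$ be a family of primes of height one, and let $\UU$ be a non-principal ultrafilter on $I$.
We consider two cases: the family is \emph{constant} if all $\pp_i$ are equal, and \emph{moving} if they are pairwise distinct.
The ultraproduct $\OO^\ast = \prod_i \OO_{\pp_i}/\UU$ is a valuation ring of the field $L^\ast = \prod_i L_{\pp_i}/\UU$.
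Its maximal ideal is generated by the class $\varpi$ of a family of uniformisers.
We put
\begin{equation}\label{eq:notation}
  V = \OO^\ast[1/\varpi], \qquad \OO = \OO^\ast \Big/ \bigcap_{n \geq 0} \varpi^n \OO^\ast, \qquad F = \Frac(\OO).
\end{equation}
Then $\OO$ is a DVR, $V$ is a valuation ring of $L^\ast$ with residue field $F$,
and $\OO^\ast$ is the preimage of $\OO$ under $V \to F$.
In both cases $K \subseteq V$.
In the moving case we even have $K \subseteq \OO^\ast$,
because a non-zero element of $R$ lies in only finitely many primes of height one.

The second part of the next proposition is a version of \cite[Proposition~2.20 and Remark~2.21]{Dit}.
We include a proof, since we work with strict henselisations and also need the constant case.

\begin{proposition}\label{prop:fs}
  With the notation \eqref{eq:notation}:
  \begin{enumerate}
  \item In both cases, $F$ is separable over $K$.
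  \item In the moving case, $\OO$ is formally smooth over $K$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Let $K'/K$ be finite and purely inseparable, and let $R'$ be the integral closure of $R$ in $K'$.
  It is finite and radicial over $R$.
  For every $\pp$ of height one, $R'_\pp$ is therefore a DVR.
  The ring $R' \otimes_R \OO_\pp$ is finite and radicial over $\OO_\pp$, and ind-\'etale over $R'_\pp$, so it is a DVR as well.

  Since $R'$ is a finitely presented $R$-module, we have
  \[ R' \otimes_R \OO^\ast = \prod_i (R' \otimes_R \OO_{\pp_i})/\UU. \]
  This is a local ring with principal maximal ideal.
  Its quotient $R' \otimes_R \OO$ is finite over $\OO$, with non-zero generic fibre $K' \otimes_K F$.
  It is thus a one-dimensional noetherian local ring with principal maximal ideal, i.e.\ a DVR.
  Its localisation $K' \otimes_K F$ is reduced, which proves (1).
  In the moving case $R' \otimes_R \OO = K' \otimes_K \OO$, which proves (2).
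\end{proof}

Formal smoothness lets us return from these large rings to varieties.

\begin{lemma}\label{lem:popescu}
  Let $\OO$ be any DVR which is formally smooth over a field $K$, with fraction field $F$.
  Let $X$ be a $K$-scheme of finite type and $g \in X(F)$.
  Then there are a smooth integral $K$-scheme $Y$, a $K$-morphism $\Spec \OO \to Y$,
  an open subscheme $Y' \subseteq Y$ containing the image of $\Spec F$,
  and a morphism $Y' \to X$ which induces $g$.
\end{lemma}
\begin{proof}
  By Popescu's theorem \cite[Tag~07GC]{Stacks}, the geometrically regular $K$-algebra $\OO$
  is a filtered colimit of smooth $K$-algebras $B_j$.
  A uniformiser of $\OO$ comes from an element $\varpi$ of some $B_j$.
  After increasing $j$, the point $g$ comes from $X(B_j[1/\varpi])$.
  Let $Y$ be the connected component of $\Spec B_j$ to which $\Spec \OO$ maps, and let $Y'$ be given by $\varpi \neq 0$.
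\end{proof}

\section{Points of algebraic groups over formally smooth valuation rings}
\label{sec:groups}

From now on, an \emph{algebraic group} is a smooth group scheme of finite type over a field, not necessarily affine or connected.
Subgroups are closed and smooth unless we say otherwise.
A variety is \emph{unirational} if it is dominated by an open subset of an affine space over its base field.
We fix an algebraic group $G$ over a field $K$.
We will use Chevalley's theorem that over an algebraically closed field,
a connected algebraic group is an extension of an abelian variety by a connected affine group.
It implies that every morphism from $\PP^1$ to an algebraic group is constant.

Call a morphism from an open subset of $\PP^1$ to a group a \emph{pointed rational curve}
if it sends some rational point to the identity.
The pointed rational curves in $G_{K^\sep}$ generate a connected subgroup.
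This subgroup is dominated by a product of finitely many of the curves \cite[Expos\'e~VI$_{\mathrm{B}}$, \S7]{SGA3},
so it is unirational over $K^\sep$.
It is stable under $\Gal(K^\sep/K)$ and under conjugation by the dense subgroup $G(K^\sep)$.
It therefore descends to a connected normal subgroup of $G$.

\begin{definition}
  We write $G_\uni$ for this subgroup, and $\pi \colon G \to Q = G/G_\uni$ for the quotient map.
  We call $G$ \emph{wound} if $G_{K^\sep}$ has no subgroup isomorphic to $\Ga$ or $\Gm$.
\end{definition}

For connected unipotent groups this is the usual notion of woundness \cite[Proposition~B.3.2]{CGP}.

\begin{lemma}\label{lem:uni}
  \mbox{}
  \begin{enumerate}
  \item If $K'/K$ is a separable field extension and $h$ is a rational map from $\PP^1_{K'}$ to $G_{K'}$,
    then $\pi \circ h$ is constant.
  \item Every subgroup of $G_{K^\sep}$ that is unirational over $K^\sep$ is contained in $(G_\uni)_{K^\sep}$.
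  \item The group $G_\uni$ is trivial if and only if $G$ has no non-trivial unirational subgroup.
    In this case $G$ is wound.
  \end{enumerate}
\end{lemma}
\begin{proof}
  For $K' = K^\sep$, statement (1) holds because a translate of $h$ is a pointed rational curve.
  In general, $h$ comes from a morphism $W \to G$, where $W$ is open in $\PP^1_B$
  and $B$ is a smooth integral $K$-scheme whose function field is contained in $K'$.
  By the first case, the two induced morphisms $W \times_B W \to Q$ agree on $K^\sep$-points.
  These points are schematically dense in the smooth scheme $W \times_B W$,
  so the two morphisms are equal. This proves (1).

  Any two $K^\sep$-points of an open subset of affine space lie on a line, so (2) follows from (1).
  If $G_\uni$ is trivial, then (2) shows that $G$ is wound and has no non-trivial unirational subgroup.

  Suppose that $G_\uni$ is non-trivial.
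  Over $\overline{K}$ it has no non-zero abelian variety as a quotient, so it is affine.
  If it contains a non-trivial torus, we are done, since tori are unirational \cite[8.13]{Bor}.
  Otherwise it is unipotent, because it has a maximal torus defined over $K$ \cite[Theorem~18.2]{Bor}.
  Let $H$ be the last non-trivial term of its lower central series. This is a connected commutative group.
  The commutator subgroup of two connected subgroups is dominated by a product of copies of them,
  so $H$ is unirational over $K^\sep$, and hence over a finite separable extension $K'$ of $K$.
  The Weil restriction of $H_{K'}$ is then unirational over $K$, and it surjects onto $H$ by the norm map.
  Thus $H$ is unirational over $K$.
\end{proof}

\begin{remark}\label{rem:rosengarten}
  Rosengarten has shown that a connected algebraic group which becomes unirational over a separable extension
  is already unirational \cite{Ros}.
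  Hence $G_\uni$ is the maximal unirational subgroup of $G$.
  We use this only in Corollary~\ref{cor:dense}.
\end{remark}

\begin{lemma}\label{lem:structure}
  Let $K$ be separably closed, and let $G$ be connected and wound.
  \begin{enumerate}
  \item There is a chain $1 = G_0 \subseteq \dotsb \subseteq G_r = G$ of connected subgroups,
    each normal in the next, whose successive quotients are commutative and wound.
  \item The group $G_{\overline{K}}$ is an extension of an abelian variety by a connected unipotent group.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $U$ be the largest connected affine normal subgroup of $G$.
  The quotient $P = G/U$ has no non-trivial connected affine normal subgroup, i.e.\ it is a pseudo-abelian variety.
  By Totaro's theorem \cite[Theorem~2.1]{Tot}, $P$ is commutative and is an extension of a unipotent group by an abelian variety.
  In particular $P$ is wound.

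  The group $U$ contains no non-trivial torus, so it is unipotent \cite[Theorem~18.2]{Bor}, and it is wound.
  A non-trivial connected wound unipotent group has a non-trivial connected central subgroup with wound quotient
  \cite[Proposition~B.3.2]{CGP}. Induction gives (1).

  A torus in $G_{\overline{K}}$ maps trivially to $P_{\overline{K}}$.
  It therefore lies in $U_{\overline{K}}$ and is trivial.
  Now (2) follows from Chevalley's theorem.
\end{proof}

We first treat valuation rings of arbitrary rank with separable residue field.
The essential input is the following result \cite[10.2/7]{BLR}:
a connected commutative algebraic group $H$ over a field $k$ which contains neither $\Ga$ nor $\Gm$
is an open subscheme of a proper $k$-scheme $\overline{H}$ with $\overline{H}(k) = H(k)$.

\begin{proposition}\label{prop:separable}
  Let $G$ be wound.
  Let $V \supseteq K$ be a valuation ring with fraction field $L$, whose residue field is separable over $K$.
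  Then $G(V) = G(L)$.
\end{proposition}
\begin{proof}
  The strict henselisation of $V$ is a valuation ring dominating $V$, and its residue field is still separable over $K$.
  By Remark~\ref{rem:points} we may therefore assume that $V$ is strictly henselian.
  Then $V$ contains a separable closure of $K$, over which the residue field remains separable.
  So we may assume that $K$ is separably closed.
  Every component of $G$ now has a rational point, and after a translation we may assume that $G$ is connected.

  Suppose that $G$ is commutative, and choose $\overline{G}$ as above.
  A point $g \in G(L)$ extends to a morphism $\Spec V \to \overline{G}$. Let $z$ be the image of the closed point.
  The residue field of $z$ is separable over $K$, so the closure of $z$ is a geometrically reduced variety and has a $K$-point.
  This closure is therefore not contained in the closed set $\overline{G} \setminus G$.
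  Hence $z \in G$ and $g \in G(V)$.

  By Lemma~\ref{lem:structure}~(1), it remains to show that the claim passes from a normal subgroup $H$ and the quotient $G/H$ to $G$.
  The image of $g \in G(L)$ lies in $(G/H)(V)$.
  It lifts to some $g' \in G(V)$, since $G \to G/H$ is smooth and surjective and $V$ is strictly henselian.
  Then $g'^{-1}g \in H(L) = H(V)$, so $g \in G(V)$.
\end{proof}

When the residue field is inseparable, wound groups can have points with poles.
The next lemma shows that on the affine line, every polar part comes from a rational curve.
It is an elementary instance of the constancy of torsors over $\PP^1$; see \cite{BCS} for much more general results of this kind.

\begin{lemma}\label{lem:line}
  Let $H$ be a connected algebraic group over a field $k$
  such that $H_{\overline{k}}$ is an extension of an abelian variety by a connected unipotent group.
  Let $x$ be a closed point of $\Aff^1_k$, let $\OO$ be the henselisation of its local ring, and let $F = \Frac(\OO)$.
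  Then every $g \in H(F)$ can be written as $g = hg'$, where $g' \in H(\OO)$
  and $h \colon \PP^1_k \setminus \{x\} \to H$ is a morphism with $h(\infty) = 1$.
\end{lemma}
\begin{proof}
  There is an \'etale morphism $C \to \PP^1_k$, whose fibre over $x$ is a single point $y$ with the same residue field as $x$,
  such that $g$ comes from $H(C \setminus \{y\})$.
  The schemes $C$ and $\PP^1_k \setminus \{x\}$ form an elementary Nisnevich square.
  By gluing we obtain a right $H$-torsor $E$ on $\PP^1_k$, which we view as an fppf sheaf,
  with a section $\sigma$ over $\PP^1_k \setminus \{x\}$ and a section $\tau$ over $C$
  such that $\tau = \sigma g$ over $C \setminus \{y\}$.
  It suffices to find a global section $s$ of $E$ with $s(\infty) = \sigma(\infty)$.
  Indeed, writing $s = \sigma h$ and $\tau = s g'$ then gives the claim.

  Choose a finite extension $k'/k$ over which $H$ is an extension of an abelian variety $A$ by a split unipotent group $U$.
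  Since $C_{k'}$ is a smooth curve and $A$ is proper, the image of $g$ in $A$ extends to all of $C_{k'}$.
  Hence the $A$-torsor induced by $E_{k'}$ is trivial, and $E_{k'}$ comes from a $U$-torsor.
  That torsor is trivial too, because $U$ is a successive extension of copies of $\Ga$ and $H^1(\PP^1_{k'}, \Ga) = 0$.
  So $E_{k'}$ has a global section $s'$, and after a translation $s'(\infty) = \sigma(\infty)$.

  Let $T = \Spec(k' \otimes_k k')$.
  The two pullbacks of $s'$ to $\PP^1_T$ differ by a morphism $u \colon \PP^1_T \to H$ which is trivial on the section at infinity.
  On the reduced scheme underlying $\PP^1_T$, a disjoint union of projective lines, $u$ is constant with value $1$.
  Thus $u$ factors through an affine open subscheme of $H$, and hence through $T$.
  It follows that $u = 1$, so $s'$ descends to the required section $s$.
\end{proof}

For commutative groups with trivial $G_\uni$, the following extension property is part of \cite[10.3/1]{BLR}.

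\begin{proposition}\label{prop:extension}
  Let $G$ be wound, and let $f$ be a rational map from a smooth integral $K$-scheme $Y$ to $G$.
  Then $\pi \circ f$ extends to a morphism $Y \to Q$.
\end{proposition}
\begin{proof}
  By Weil's extension theorem \cite[4.4/1]{BLR}, a rational map from $Y$ to an algebraic group is defined everywhere
  once it is defined in codimension one.
  So let $\eta \in Y$ have codimension one, and let $y_1, \dotsc, y_d$ be \'etale coordinates near $\eta$, where $d = \dim Y$.
  The residue field of $\eta$ has transcendence degree $d-1$ over $K$,
  and it is algebraic over the field generated by the residues of the $y_i$.
  We may therefore assume that $y_1, \dotsc, y_{d-1}$ have algebraically independent residues.

  Then $K' = K(y_1, \dotsc, y_{d-1})$ is contained in $\OO_{Y,\eta}$,
  and $\OO_{Y,\eta}$ is a localisation of an \'etale algebra over the local ring of a closed point of $\Aff^1_{K'}$.
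  Let $k = K'^{\,\sep}$.
  The closed points of $\Aff^1_k$ have separably closed residue fields.
  Hence the strict henselisation $\OO$ of $\OO_{Y,\eta}$ is the henselisation of $\Aff^1_k$ at a closed point.

  The map $f$ gives a point $g \in G(\Frac \OO)$.
  By Remark~\ref{rem:points} it suffices to show that $\pi(g) \in Q(\OO)$.
  After a translation by an element of $G(k)$, we may assume that $g$ lies in the identity component.
  By Lemma~\ref{lem:structure}~(2) we can apply Lemma~\ref{lem:line}, and write $g = hg'$ as there.
  Since $k/K$ is separable and $h(\infty) = 1$, Lemma~\ref{lem:uni}~(1) gives $\pi \circ h = 1$.
  Thus $\pi(g) = \pi(g') \in Q(\OO)$.
\end{proof}

\begin{corollary}\label{cor:dvr}
  Let $G$ be wound, and let $\OO$ be a DVR which is formally smooth over $K$, with fraction field $F$.
  Then $\pi(G(F)) \subseteq Q(\OO)$.
\end{corollary}
\begin{proof}
  Apply Lemma~\ref{lem:popescu} to a point $g \in G(F)$.
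  By Proposition~\ref{prop:extension}, the composite $Y' \to G \to Q$ extends to $Y$.
  The resulting morphism $\Spec \OO \to Y \to Q$ extends $\pi(g)$.
\end{proof}

By Example~\ref{ex:basic}, it would not suffice here to assume that $F$ is separable over $K$.

We can now prove the main technical result.
A \emph{model} of a $K$-variety means a separated scheme of finite type over $R[1/a]$, for some non-zero $a \in R$,
with that variety as generic fibre.
Any two models agree after a further element is inverted, so the choice of models below is immaterial.

\begin{theorem}\label{thm:generic}
  Let $R$ be a noetherian normal Japanese domain with fraction field $K$, and let $G$ be wound.
  Let $\mathcal{G}$ and $\mathcal{Q}$ be models of $G$ and $Q$.
  Then for almost all primes $\pp$ of height one,
  \[ \pi(G(L_\pp)) \subseteq \mathcal{Q}(\OO_\pp) \qquad\text{and}\qquad G(L_\pp) = G_\uni(L_\pp) \cdot \mathcal{G}(\OO_\pp). \]
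\end{theorem}
\begin{proof}
  Suppose that the inclusion fails infinitely often.
  Then there are distinct primes $\pp_i$, $i \in \mathbb{N}$, at which the models are defined,
  and points $g_i \in G(L_{\pp_i})$ with $\pi(g_i) \notin \mathcal{Q}(\OO_{\pp_i})$.
  Choose a non-principal ultrafilter on $\mathbb{N}$, and use the notation \eqref{eq:notation} for this moving family.
  The $g_i$ define a point $g \in G(L^\ast)$.
  By Remark~\ref{rem:points}, $\pi(g)$ does not lie in $\mathcal{Q}(\OO^\ast)$,
  and this set equals $Q(\OO^\ast)$ because $K \subseteq \OO^\ast$.

  The residue field $F$ of $V$ is separable over $K$ by Proposition~\ref{prop:fs}~(1),
  so $g \in G(V)$ by Proposition~\ref{prop:separable}.
  Let $\overline{g} \in G(F)$ be its reduction.
  The DVR $\OO$ is formally smooth over $K$ by Proposition~\ref{prop:fs}~(2),
  so $\pi(\overline{g}) \in Q(\OO)$ by Corollary~\ref{cor:dvr}.

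  Let $\Spec B \subseteq Q$ be an affine open subscheme through which this $\OO$-point factors.
  It contains the image of the closed point of $\Spec V$ under $\pi(g)$.
  So $\pi(g)$ is given by a homomorphism $B \to V$, whose composite with $V \to F$ takes values in $\OO$.
  This homomorphism takes values in $\OO^\ast$, a contradiction.

  For the equality, invert an element of $R$ so that $\pi$ extends to a smooth surjective morphism $\mathcal{G} \to \mathcal{Q}$.
  If the inclusion holds at $\pp$ and $g \in G(L_\pp)$,
  then $\pi(g)$ lifts to some $g' \in \mathcal{G}(\OO_\pp)$, since $\OO_\pp$ is strictly henselian.
  Now $g g'^{-1} \in G_\uni(L_\pp)$.
\end{proof}

The finitely many remaining primes are handled by the constant case of the same construction.
For commutative groups the statement is contained in \cite[10.2/1]{BLR}.

\begin{proposition}\label{prop:bounded}
  Let $R$ and $G$ be as in Theorem~\ref{thm:generic}, and let $\pp$ be a prime of height one with uniformiser $\varpi$.
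  Cover $G$ by finitely many affine open subschemes, each with a closed embedding into an affine space.
  Then there is an $m$ such that every point of $G(L_\pp)$ lies in one of these charts and has coordinates in $\varpi^{-m}\OO_\pp$ there.
  In particular, $G(L_\pp)$ is bounded in the sense of \cite[1.1/2]{BLR}.
\end{proposition}
\begin{proof}
  Otherwise, choose for each $n \in \mathbb{N}$ a point $g_n$ violating the condition for $m = n$.
  Use the notation \eqref{eq:notation} for the constant family indexed by $\mathbb{N}$.
  By Propositions~\ref{prop:fs}~(1) and~\ref{prop:separable}, the point $g \in G(L^\ast)$ defined by the $g_n$ lies in $G(V)$.
  It factors through one chart, with coordinates in $V = \OO^\ast[1/\varpi]$, and hence in $\varpi^{-m}\OO^\ast$ for some $m$.
  By \L o\'s's theorem, infinitely many $g_n$ satisfy the condition for this $m$. This is impossible for $n \geq m$.
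\end{proof}

\section{Applications to N\'eron models and rational points}
\label{sec:applications}

Let $S$ be a Dedekind scheme, i.e.\ an integral noetherian normal scheme of dimension one, with function field $K$.
For a closed point $s$, we write $\kappa(s)$ for its residue field, $\OO_s$ for a strict henselisation of its local ring, and $L_s = \Frac(\OO_s)$.
We use three standard facts, none of which requires commutativity.
\begin{enumerate}
\item[(N1)] A smooth separated group scheme $\mathcal{G}$ of finite type over $S$ is the N\'eron model of its generic fibre
  if and only if $\mathcal{G}(\OO_s) = \mathcal{G}(L_s)$ for all closed points $s$ \cite[1.2/4 and 7.1/1]{BLR}.
\item[(N2)] An algebraic group $G$ over $K$ has a N\'eron model over the local ring at $s$ if $G(L_s)$ is bounded \cite[1.3/1]{BLR}.
\item[(N3)] It has a N\'eron model over $S$ if it has one over a dense open subscheme
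  and over the local ring at each of the remaining points \cite[1.4/1]{BLR}.
\end{enumerate}

\begin{corollary}\label{cor:neron}
  Let $S$ be excellent, and let $G$ be an algebraic group over $K$ without non-trivial unirational subgroups.
  Then $G$ has a N\'eron model over $S$.
\end{corollary}
\begin{proof}
  By Lemma~\ref{lem:uni}~(3), $G$ is wound and $G_\uni$ is trivial.
  Extend $G$ to a smooth separated group scheme $\mathcal{G}$ of finite type over a dense affine open subscheme $S' \subseteq S$.
  By Theorem~\ref{thm:generic}, we have $\mathcal{G}(\OO_s) = G(L_s)$ for almost all closed points $s \in S'$.
  After removing the exceptions from $S'$, we see from (N1) that $\mathcal{G}$ is a N\'eron model over $S'$.
  At each point of $S \setminus S'$ there is a local N\'eron model, by Proposition~\ref{prop:bounded} and (N2).
  We conclude by (N3).
\end{proof}

\begin{proposition}\label{prop:converse}
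  Let $S$ be excellent.
  Assume that $S$ is a curve over a field, or that infinitely many closed points of $S$ have perfect residue field.
  If $G$ has a N\'eron model over $S$, then $G$ has no non-trivial unirational subgroup.
\end{proposition}
\begin{proof}
  We first claim that every monic irreducible polynomial $\varphi \in K[T]$ has a zero in $\kappa(s)^\sep$
  for infinitely many closed points $s$.
  This is clear if infinitely many $\kappa(s)$ are perfect.
  So let $S$ be a curve over a field $k$ of characteristic $p>0$,
  and write $\varphi(T) = \psi(T^q)$ with $\psi$ separable and $q$ a power of $p$.
  The normalisation of $S$ in the extension generated by a zero $a$ of $\psi$ is \'etale over almost all points of $S$.
  We may replace $S$ by it, and must then find infinitely many $s$ at which the residue of $a$ is a $q$-th power in $\kappa(s)^\sep$.

  A rational function on $S$ which is transcendental over $k$ takes almost all closed points of $\Aff^1_k$ as values.
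  If $a$ is transcendental over $k$, we take the points where $a$ has a value $c^q$ with $c \in k^\sep$.
  Otherwise we replace $k$ by $k(a)$, choose a transcendental function,
  and take the points where it has a value $a^{1/q} + c$ with $c \in k^\sep$.
  This proves the claim.

  Now suppose that $G$ has a non-trivial unirational subgroup.
  Since $K$ is infinite, there is a non-constant rational map $f$ from $\PP^1_K$ to $G$.
  It is not a morphism, so after a change of coordinate it is undefined at the closed point of $\Aff^1_K$ given by some $\varphi$.
  By the claim, for infinitely many $s$ there is a $w_s \in \OO_s$ such that $\varphi(w_s)$ is a non-zero non-unit.
  Let $\OO^\ast \subseteq L^\ast$ be a non-principal ultraproduct over these $s$, and let $w \in \OO^\ast$ be the class of the $w_s$.

  Under the map $K[T] \to \OO^\ast$, $T \mapsto w$, the preimage of the maximal ideal is $(\varphi)$,
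  and the kernel is a strictly smaller prime ideal, hence zero.
  Thus $K(T) \subseteq L^\ast$ and $\OO^\ast \cap K(T) = K[T]_{(\varphi)}$.
  The N\'eron model gives $G(\OO^\ast) = G(L^\ast)$ by (N1).
  By Remark~\ref{rem:points}, $f$ then lies in $G(K[T]_{(\varphi)})$, contrary to the choice of $\varphi$.
\end{proof}

This completes the proof of Theorem~\ref{thm:intro-neron}.
We turn to rational points, where it matters that Theorem~\ref{thm:generic} holds for bases of any dimension.

\begin{lemma}\label{lem:wound-finite}
  Let $K$ be a finitely generated field, and let $U$ be a connected wound unipotent group over $K$.
  Then the image of $U(K)$ in $U/U_\uni$ is finite.
\end{lemma}
\begin{proof}
  In characteristic zero $U$ is trivial, and for finite $K$ there is nothing to prove.
  Otherwise let $X$ be a normal projective variety over $\mathbb{F}_p$ with function field $K$.
  Let $f_1, \dotsc, f_n$ generate the coordinate ring of the affine group $U/U_\uni$, and view them as functions on $U$.

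  We apply Theorem~\ref{thm:generic} to the members of a finite affine cover of $X$.
  It shows that for almost all prime divisors of $X$, none of the elements $f_j(g)$, $g \in U(K)$, has a pole along that divisor.
  Along each of the other prime divisors the pole orders are bounded,
  by Proposition~\ref{prop:bounded} with $U$ itself as the only chart.
  So there is a Weil divisor $D$ on $X$ such that all $f_j(g)$ lie in $H^0(X, \OO_X(D))$.
  This is a finite set.
\end{proof}

\begin{theorem}\label{thm:mw}
  Let $G$ be an algebraic group over a finitely generated field $K$.
  Then $G(K)/G_\uni(K)$ is finitely generated, and it is finite if $G$ is affine.
\end{theorem}
\begin{proof}
  The group in question is $\pi(G(K))$.
  Passing to a subgroup of finite index, we may assume that $G$ is connected.

  Suppose first that $G$ is affine, and let $T$ be a maximal torus.
  The formation of $G_\uni$ commutes with finite separable extensions, so we may enlarge $K$ and assume that $T$ is split.
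  By Lemma~\ref{lem:uni}~(2), $T \subseteq G_\uni$.
  For $g \in G(K)$, both $T$ and $gTg^{-1}$ are maximal split tori of the connected affine group $G_\uni$.
  They are therefore conjugate under $G_\uni(K)$ \cite[Theorem~C.2.3]{CGP}, so
  \[ G(K) = G_\uni(K) \cdot N_G(T)(K). \]
  The centraliser $C$ of $T$ has finite index in $N_G(T)$, so it suffices to show that $\pi(C(K))$ is finite.

  The group $C$ is connected and $C/T$ is unipotent \cite[12.1]{Bor}.
  By \cite[Theorem~B.3.4]{CGP}, $C/T$ has a split normal subgroup with wound quotient $U$.
  The kernel $B$ of $C \to U$ is a successive extension of copies of $\Ga$ and $\Gm$.
  Hence $B$ is a rational variety, and all $B$-torsors over fields are trivial.
  The first property gives $B \subseteq G_\uni$, so $\pi|_C$ factors through a homomorphism $U \to Q$.
  By the second, every pointed rational curve in $U_{K^\sep}$ lifts to a rational map to $C_{K^\sep}$,
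  and so has trivial image in $Q$ by Lemma~\ref{lem:uni}~(1).
  Thus $\pi|_C$ factors through $U/U_\uni$, and $\pi(C(K))$ is finite by Lemma~\ref{lem:wound-finite}.

  In general, $G$ has an affine normal subgroup scheme $H$, possibly not smooth, such that $A = G/H$ is an abelian variety \cite[9.2/1]{BLR}.
  The Zariski closure $H'$ of $H(K)$ is a smooth affine subgroup of $G$, and $H'_\uni \subseteq G_\uni$.
  By the affine case, $\pi(H(K))$ is finite.
  The quotient $G(K)/H(K)$ embeds into $A(K)$, which is finitely generated by the theorem of Mordell--Weil and Lang--N\'eron \cite{LN}.
  Hence $\pi(G(K))$ is finitely generated.
\end{proof}

\begin{corollary}\label{cor:dense}
  Let $G$ be a connected affine algebraic group over an infinite finitely generated field $K$.
  \begin{enumerate}
  \item The group $G(K)$ is finite if and only if $G$ has no non-trivial unirational subgroup.
  \item The group $G(K)$ is Zariski dense in $G$ if and only if $G$ is unirational.
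  \end{enumerate}
\end{corollary}
\begin{proof}
  A unirational variety over an infinite field has dense rational points, which gives one implication in each part.
  If $G$ has no non-trivial unirational subgroup, then $G_\uni$ is trivial by Lemma~\ref{lem:uni}~(3),
  and $G(K)$ is finite by Theorem~\ref{thm:mw}.
  If $G(K)$ is dense, then the finite set $\pi(G(K))$ is dense in the connected group $Q$, so $Q$ is trivial.
  Thus $G = G_\uni$, which is unirational by Remark~\ref{rem:rosengarten}.
\end{proof}

\end{document}
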